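# The sequence length needed to reconstruct a phylogeny: threshold and exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many sites are needed to reconstruct an $n$-leaf phylogeny with arbitrary branch lengths in $[f,g]$ under a time-reversible model. In the interior of the phase where ancestral states can be reconstructed, $\Theta(\log n)$ sites are necessary and sufficient. This holds beyond the Kesten–Stigum bound $g_{\rm KS}$ and needs no discretization of branch lengths. In the exterior of that phase, the requirement is $n^{2(g/g_{\rm KS}-1)}$ up to logarithmic factors. Both upper bounds are attained in polynomial time, and the logarithmic one by a distance-based method in the sense of Roch.

## 1. Introduction

### 1.1 The model

Let $Q$ be a rate matrix on $[q]$ with positive off-diagonal entries, reversible with respect to $\pi$. Let $-\lambda$ be its largest nonzero eigenvalue. Let $\nu$ be a corresponding right eigenvector with $\sum_x\pi_x\nu(x)^2=1$. Put
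$$M_t=e^{tQ},\qquad g_{\rm KS}=\frac{\log 2}{2\lambda},\qquad J=\mathbf 1\pi-I .$$
The rate matrix $J$ resamples the state from $\pi$ at rate one.

A *phylogeny* is a rooted binary tree with labelled leaves and edge lengths in $[f,g]$, where $0<f\le g$. At each of $k$ independent sites, the root state $\sigma_\rho$ has law $\pi$, and an edge of length $t$ applies $M_t$. From the sequences at the $n$ leaves we must recover the unrooted topology. Let $k^*(n)$ be the least $k$ for which some estimator succeeds with probability at least $2/3$ on every phylogeny. Counting topologies gives $k^*(n)=\Omega(\log n)$.

Call $(Q,f,g)$ **solvable** if the single-site mutual information $I(\sigma_\rho;\sigma_{\rm leaves})$ is bounded away from zero over all phylogenies.

Constants and algorithms may depend on $Q,f,g$ and on the error exponent $\gamma$ below. The letters $c,K$ denote positive constants that may change from line to line.

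### 1.2 Previous results

Erdős, Steel, Székely and Warnow [4] showed that $k^*$ is at most polynomial. Steel conjectured that it is logarithmic in the solvable phase of the two-state symmetric (CFN) model. Mossel [11] conjectured such a transition for general models. The best results we know are the following.

* **Below $g_{\rm KS}$.** Mossel [11] proved $O(\log n)$ for CFN on balanced trees. For general trees, $O(\log n)$ was proved by Daskalakis, Mossel and Roch [3] for symmetric models (see also [10]), by Roch [15] for all reversible models using distances, and by Roch and Sly [16] for maximum likelihood under symmetric models. As [16] notes, these general-tree results need branch lengths to lie on a fixed grid. Without a grid, Mossel, Roch and Sly [14] obtained $O(\log^2 n)$ for reversible models on balanced trees.
* **Beyond $g_{\rm KS}$.** Solvability can persist beyond $g_{\rm KS}$. It does so for the symmetric (Potts) model with any $q\ge5$ [17]. Mossel, Roch and Sly [13] obtained $O(\log n)$ on balanced trees for the Potts model when $\lambda g<\log 2$ and $q$ is sufficiently large in terms of $g$. They asked whether the threshold for phylogeny reconstruction is the solvability threshold, $g_{\rm KS}$, or another value.
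* **In the unsolvable phase.** Polynomial lower bounds appear in [11, 13]. With $\alpha$ as below, the bounds of [11] for CFN on balanced trees are $n^{\alpha/2-o(1)}$ from below and $n^{2\alpha+o(1)}$ from above.

### 1.3 New results

**Theorem 1.** Fix $Q$, $0<f\le g$ and $\gamma>0$. Put $\alpha=2(g/g_{\rm KS}-1)$.

**(a)** If $(Q+\eta J,f,g)$ is solvable for some $\eta>0$, a polynomial-time algorithm recovers every phylogeny from $O(\log n)$ sites with probability $1-O(n^{-\gamma})$.

**(b)** If $g>g_{\rm KS}$, a polynomial-time algorithm does so from $O(n^\alpha\log^4n)$ sites.

**(c)** If $g>g_{\rm KS}$ and $(Q,f,g)$ is not solvable, then $k^*(n)=\Omega(n^\alpha)$.

Let $g_c$ be the usual reconstruction threshold: the supremum of those $t$ for which the root information stays bounded away from zero on complete binary trees with all lengths $t$.

Call $Q$ *equal-input* if it is a multiple of $J$. Call it *group-based* if the states form an abelian group and $Q_{xy}$ depends only on $y-x$. These classes include all two-state models and the Jukes–Cantor, Kimura, F81 and Potts models.

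**Corollary 2.**

1. For every $Q$ and every $g<g_{\rm KS}$, we have $k^*(n)=\Theta(\log n)$.
2. For equal-input and group-based $Q$,
$$k^*(n)=\begin{cases}\Theta(\log n)&\text{if } g<g_c,\\ n^{\alpha+o(1)}&\text{if } g>g_c.\end{cases}$$
3. Fix $f,g$. On each line $\{Q+sJ\}$, all rate matrices but at most one satisfy the following dichotomy: $k^*(n)=\Theta(\log n)$ if the model is solvable, and $k^*(n)=n^{\alpha+o(1)}$ with $\alpha>0$ otherwise. In particular, the dichotomy holds for almost every reversible $Q$.

This answers the question of [13] away from the phase boundary, which we do not treat. For Potts models with $q\ge5$, the exponent jumps at $g_c$ from zero to a positive value.

Roch [15] calls a method *distance-based* if it sees only the empirical joint distributions of pairs of leaves. He asks whether such methods need longer sequences than unrestricted ones.

**Theorem 3.** If $k\le c\sqrt n$, then with probability at least $1-e^{-cn}$ the pairwise empirical distributions determine the entire data set up to the order of the sites. For $k=O(\log n)$ it can be recovered in polynomial time. Consequently, Theorem 1(a) holds with a distance-based algorithm.

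### 1.4 Method

As in [3, 11], we estimate ancestral sequences while building the tree. Three ingredients take this scheme to the threshold.

First, we replace the usual ancestral estimator by a compression. The symbols produced by a subtree are clustered according to how they predict its sibling. Clustering by context is familiar from language models and hierarchical grammars; see, for example, [8]. We show that the compression error is dominated by the extra noise $\eta J$ in the less-noisy order, so it does not accumulate. For earlier uses of this order and of quantized messages on trees, see [5, 6].

Second, we reuse the same sites at all levels. The analysis tracks empirical channels and uses exchangeability of the sites in place of independence.

Third, we build the tree by a dynamic program whose decisions within a clade depend only on the data in that clade. This makes a union bound possible without discretization.

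## 2. Channels

### 2.1 Comparing channels

Distributions are row vectors and functions are column vectors. A *channel* is a stochastic matrix $C$ with $q$ rows. The channel $C\otimes C'$ sends one input independently through $C$ and $C'$. The channel $\phi C$ applies a map $\phi$ to the output of $C$.

Give $\Delta=\{\ell\ge0:\pi\ell=1\}$ the metric $\sum_x\pi_x|\ell(x)-\ell'(x)|$. Let $\mu_C$ be the law of the likelihood vector $C(\cdot,Y)/(\pi C)_Y\in\Delta$, where $Y\sim\pi C$. It has mean $\mathbf 1$, and the metric is the $\ell^1$ distance between the corresponding posteriors. Let $W(C,D)$ be the Wasserstein-1 distance between $\mu_C$ and $\mu_D$. For a fixed output alphabet, $C\mapsto\mu_C$ is continuous.

For a positive distribution $p$ and a vector $v$ with $v\mathbf 1=0$, put
$$F_C(p,v)=\sum_y\frac{(vC)_y^2}{(pC)_y}=\int\frac{(v\ell)^2}{p\ell}\,d\mu_C(\ell).$$
Write $C\succeq D$ if $F_C\ge F_D$ everywhere.

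This is the classical less-noisy order. Indeed, $-F_C$ is the Hessian of the mutual information $I(p,C)$ as a function of the input law. So $C\succeq D$ means that $I(\cdot,C)-I(\cdot,D)$ is concave. Equivalently, $I(U;Y_C)\ge I(U;Y_D)$ for every joint law of a variable $U$ and the input.

The order is preserved by precomposition, since $F_{MC}(p,v)=F_C(pM,vM)$. It is also preserved by $\otimes$: replace one factor at a time in
$$I(U;Y,Y')=I(U;Y')+I(U;Y\mid Y').$$

Put
$$M^\eta_t=e^{t(Q+\eta J)}=e^{-\eta t}M_t+(1-e^{-\eta t})\mathbf 1\pi .$$
We have $vM_t^\eta\ell=e^{-\eta t}vM_t\ell$ and $pM_t^\eta\ell\ge e^{-\eta t}pM_t\ell$. Hence, for every channel $D$,
$$F_{M_t^\eta D}\le e^{-\eta t}F_{M_tD}.\tag{1}$$

### 2.2 Solvability gives full rank

Assume the hypothesis of Theorem 1(a) for the rest of this section.

A *lumping* is a partition of $[q]$ whose space of blockwise constant functions is $Q$-invariant, or equivalently $(Q+\eta J)$-invariant. Replacing states by their blocks gives another model of our type, and this operation commutes with adding $\eta J$.

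Choose a lumping with the fewest blocks for which $Q+\eta J$ remains solvable, and apply it to the data. We may thus assume that **no proper lumping of $(Q+\eta J,f,g)$ is solvable.**

Let $\mathcal K$ be the set of root-to-leaves channels of all phylogenies under $Q+\eta J$. It includes the identity channel, which comes from the one-vertex tree.

**Lemma 4.** There is $c>0$ such that $\int(v\ell)^2d\mu_D\ge c\|v\|_1^2$ for all $D\in\mathcal K$ and $v\in\mathbb R^q$.

*Proof.* Let $\overline{\mathcal K}$ be the weak closure of $\{\mu_D:D\in\mathcal K\}$. It is compact. Mutual information is continuous in $\mu$, so it is bounded away from zero on $\overline{\mathcal K}$. Let $\mathcal V(\mu)$ be the linear span of the support of $\mu$; it contains $\mathbf 1$. By compactness, it suffices to show that $\mathcal V(\mu)=\mathbb R^q$ for all $\mu\in\overline{\mathcal K}$.

Joining channels with measures $\mu_1,\mu_2$ by edges of lengths $s,t\in[f,g]$ gives the image of $w\,d\mu_1d\mu_2$ under
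$$(\ell_1,\ell_2)\mapsto \frac{(M_s^\eta\ell_1)(M_t^\eta\ell_2)}{w},\qquad w=\pi\big[(M_s^\eta\ell_1)(M_t^\eta\ell_2)\big].\tag{2}$$
Here products of functions are pointwise. The weight $w$ is bounded below, so the join is continuous in $(\mu_1,\mu_2,s,t)$. Thus $\overline{\mathcal K}$ is closed under joins. By compactness, each of its elements other than the measure of the identity is a join of two of its elements.

Suppose that the minimum $r$ of $\dim\mathcal V(\mu)$ over $\overline{\mathcal K}$ is less than $q$. Write a minimizer $\mu$ as a join. By (2), $\mathcal V(\mu)$ is spanned by products of elements of $M_s^\eta\mathcal V(\mu_1)$ and $M_t^\eta\mathcal V(\mu_2)$. Both spaces contain $\mathbf 1$ and have dimension at least $r$, so both equal $\mathcal V(\mu)$. Therefore $\mathcal V(\mu)$ is closed under multiplication. It is thus the space of blockwise constant functions of a partition.

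The measure $\mu_1$ is again a minimizer, so we can repeat the argument indefinitely. There are finitely many partitions. Hence some minimizer $\mu'$ satisfies $M_u^\eta\mathcal V(\mu')=\mathcal V(\mu')$ for some $u>0$. The matrix $Q+\eta J$ is diagonalizable with real spectrum, so it is a polynomial in $M_u^\eta$. Thus $\mathcal V(\mu')$ defines a proper lumping.

Realize $\mu'$ as the channel whose output on input $x$ has law $\ell(x)\mu'(d\ell)$. This law depends only on the block of $x$. Attach this channel at every leaf of an arbitrary phylogeny. The resulting measure lies in $\overline{\mathcal K}$, so the output has information at least $c$ about the root. But the output can be generated from the lumped leaf states, whose law depends only on the lumped root state. So the lumped model is solvable, a contradiction. ∎

### 2.3 Small errors do not accumulate

Call a channel $C$ **good** if $C\succeq D$ for some $D\in\mathcal K$. Call it **$\varepsilon$-good** if it is within $W$-distance $\varepsilon$ of a good channel.

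**Lemma 5.** There are $\varepsilon,c_0\in(0,1)$ with the following properties.

1. If $C$ is $\varepsilon$-good and $0\le t\le 2g+2$, then $\|vM_tC\|_1\ge c_0\|v\|_1$ for all $v\in\mathbb R^q$.
2. If $C_1,C_2$ are $\varepsilon$-good and $t_1,t_2\in[f,g+\varepsilon]$, then $M_{t_1}C_1\otimes M_{t_2}C_2$ is good.

*Proof.* For part 1, write $v=a\pi+v_0$ with $v_0\mathbf 1=0$. Then
$$\int(v\ell)^2d\mu_C=a^2+F_C(\pi,v_0),$$
so Lemma 4 holds for every good $C$. Since $|v\ell|\le\|v\|_1/\pi_{\min}$, good channels satisfy
$$\|vC\|_1=\int|v\ell|\,d\mu_C\ge c\|v\|_1 .$$
The integrand is $(\|v\|_1/\pi_{\min})$-Lipschitz. For small $\varepsilon$, the bound therefore holds for $\varepsilon$-good channels with $c/2$. Finally, $M_t^{-1}$ is bounded for $t\le 2g+2$.

For part 2, let $W(C,C')\le\varepsilon$ and $C'\succeq D\in\mathcal K$. Let $t\in[f,g+\varepsilon]$ and $s=\min(t,g)$. The entries of $M_t$ are bounded below on $[f,g+1]$. So the function
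$$(t,\ell)\mapsto (vM_t\ell)^2/(pM_t\ell)$$
is $K\|v\|_1^2$-Lipschitz on $[f,g+1]\times\Delta$, uniformly in $p$. It follows that
$$F_{M_tC}(p,v)\ge F_{M_sD}(p,v)-2K\varepsilon\|v\|_1^2 .$$
Lemma 4 gives $F_{M_sD}(p,v)\ge c\|v\|_1^2$. For small $\varepsilon$ we therefore obtain, using (1),
$$F_{M_tC}\ge e^{-\eta f}F_{M_sD}\ge F_{M^\eta_sD}.$$
Applying this to both factors gives
$$M_{t_1}C_1\otimes M_{t_2}C_2\succeq M^\eta_{s_1}D_1\otimes M^\eta_{s_2}D_2\in\mathcal K. \qquad\blacksquare$$

## 3. A dynamic program for the topology

This section is deterministic and serves both upper bounds. Fix $\beta\ge0$ and $0<\xi\le\min(f,1)/10$, and put $g'=g+4\xi$.

### 3.1 Clades and candidates

Let $T$ be the unknown tree with its root suppressed, and let $d$ be its path metric.

A **clade** $S$ is the vertex set of one side of an edge of $T$. Its root $r(S)$ is the endpoint of that edge in $S$. Unless $S$ is a single leaf, deleting $r(S)$ splits it into two *branches*. Any two clades are disjoint, are nested, or together cover $T$.

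A **candidate** is either a leaf or a pair $A=(A_1,A_2)$ of candidates with disjoint leaf sets. The pair is ordered so that $\min A_1<\min A_2$, where $\min$ denotes the least leaf label. The *size* of a candidate is its number of leaves. For a leaf $A$ we use the convention $A_1=A_2=A$.

A leaf $x$ **fits** the clade $\{x\}$. A non-leaf candidate $A$ **fits** $S$ if $A_1,A_2$ fit clades $S_1,S_2$ contained in different branches of $S$, with $d(r(S),r(S_i))\le g'$ for $i=1,2$. A candidate that fits $S$ is the rooted tree induced by $S$ on the candidate's leaves. It may omit some leaves of $S$.

Leaves are **valid**. A pair $(A,B)$ is **valid** if $A,B$ fit disjoint clades $S_A,S_B$ whose roots are within distance $2g'$. The **signature** of $(A,B)$ is
$$(\min A_1,\min A_2,\min B_1,\min B_2)\in[n]^4 .$$

*The signature $(x_1,x_2,x_3,x_4)$ of a valid pair determines $S_A$ and $S_B$.* If $x_1=x_2$, then $S_A=\{x_1\}$. Otherwise $S_A$ is the clade that is rooted at the median of $x_1,x_2,x_3$ and avoids $x_3$. The argument for $S_B$ is symmetric.

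Let $\mathcal N(A)$ be the set of proper subcandidates of $A$, except that $\mathcal N(A)=\{A\}$ for a leaf. If $A$ is valid, every $U\in\mathcal N(A)$ thus has a well-defined clade $S_U$ that it fits. Write $r_U=r(S_U)$.

A **true subtree** is the full subtree below a vertex of the original rooted phylogeny. It is valid. It is also the only valid candidate with its signature and size, because it contains all leaves of the two clades that the signature determines.

### 3.2 The merge test

Put
$$R_1=4g+2\beta+1,\quad R_2=R_1+2\beta+4g+5,\quad R_3=R_2+2\beta+2g+3,\quad R=R_3+1.$$

Let $A,B$ be valid candidates with disjoint leaf sets. Suppose we have symmetric estimates $\hat d(U,V)$ for $U,V\in\mathcal N(A)\cup\mathcal N(B)$, with $\hat d(U,U)=0$. Call them **accurate** if there are numbers $b_U\in[-\beta,\beta]$, equal to zero for leaves, such that
$$\Big|\hat d(U,V)-\min\{R,\ d(r_U,r_V)+b_U+b_V\}\Big|\le\xi\quad\text{whenever }S_U\cap S_V=\varnothing .\tag{3}$$
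Nothing is assumed when the clades intersect. Define the four-point statistic
$$\Phi(U,U'\mid V,V')=\tfrac12\big[\hat d(U,V)+\hat d(U',V')-\hat d(U,U')-\hat d(V,V')\big].$$

The pair $(A,B)$ **passes** if the following conditions hold, both as written and with $A,B$ interchanged. In them, $U'$ denotes the sibling of $U$.

* **(T1)** $\hat d(A_i,B_j)\le R_1$ for all $i,j$.
* **(T2)** For every non-leaf $U\in\mathcal N(A)$ and every $V\in\mathcal N(B)$: if all six estimates among $U_1,U_2,U',V$ are at most $R_3$, then $\Phi(U_1,U_2\mid U',V)>f/2$.
* **(T3)** $f/2<\Phi(A_1,A_2\mid B_1,B_2)\le 2g+2\xi$.
* **(T4)** If $A$ is not a leaf, then $\Phi(U_1,U_2\mid U',B_1)\le g+2\xi$ for $U\in\{A_1,A_2\}$.

**Lemma 6.** Suppose the estimates are accurate. If $(A,B)$ is a true subtree, it passes. If $(A,B)$ passes, it is valid, and each statistic in (T4) is within $2\xi$ of $d(r_A,r_U)$, and likewise for $B$.

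*Proof.* We first record two consequences of (3). For disjoint clades, a root distance of at most $R_2+2g'$ implies $\hat d\le R_3$. Also, $\hat d\le R_3$ implies that the truncation at $R$ is inactive.

The roots of four pairwise disjoint clades span a resolved quartet, whose middle path has length at least $f$. Suppose the truncation is inactive. Then the biases cancel in $\Phi(U,U'\mid V,V')$. This statistic is within $2\xi$ of the middle length if the quartet is $UU'|VV'$, and is at most $2\xi$ otherwise. Thus
$$\Phi(U,U'\mid V,V')>f/2\iff\text{the quartet is }UU'|VV'.\tag{4}$$
Suppose instead that $U=U'$ is a leaf, or $V=V'$ is a leaf, or both. Then $\Phi$ is within $2\xi$ of the distance between the paths $[r_U,r_{U'}]$ and $[r_V,r_{V'}]$.

For a true subtree, all clades from $\mathcal N(A)$ are disjoint from all clades from $\mathcal N(B)$. The root distances in (T1) are at most $4g$, and those in (T3) and (T4) are at most $5g$. The observations above give all four conditions.

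Now suppose that $(A,B)$ passes.

*Step 1: the four top roots are close.* Some $S_{A_i}$ is disjoint from some $S_{B_j}$. This is clear if $A$ or $B$ is a leaf. Otherwise, one of the four intersections of $S_{A_1}$ or its complement with $S_{B_1}$ or its complement is empty. The claim follows because those complements contain $S_{A_2}$ and $S_{B_2}$.

For this pair, (T1) and (3) give $d(r_{A_i},r_{B_j})\le R_1+2\beta+1$. Since $A$ and $B$ are valid, $r_{A_1},r_{A_2},r_{B_1},r_{B_2}$ are all within $R_2$ of each other.

*Step 2: every $S_{A_i}$ is disjoint from every $S_{B_j}$.* Call $(U,V)$ a *conflict* if one member lies in $\mathcal N(A)$, the other lies in $\mathcal N(B)$, and
$$S_V\subseteq S_U,\qquad d(r_U,r_V)\le R_2 .$$
Suppose $S_{A_i}$ meets $S_{B_j}$. If they are not nested, then neither is a singleton and they cover $T$, so $S_{B_{3-j}}\subseteq S_{A_i}$. In either case Step 1 gives a conflict.

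Choose a conflict $(U,V)$ minimizing $|S_U|+|S_V|$. The candidate $U$ is not a leaf, since $U$ and $V$ have no common leaf. If $S_V\subseteq S_{U_i}$, then $(U_i,V)$ is a smaller conflict. If $S_{U_i}\subseteq S_V$, then $d(r_V,r_{U_i})\le g'$ and $(V,U_i)$ is a smaller conflict. Subclades of $S_U$ are nested or disjoint, so $S_V$ is disjoint from $S_{U_1}$ and $S_{U_2}$.

Thus $U_1,U_2,U',V$ have pairwise disjoint clades, with roots within $R_2+2g'$ of each other. The clade $S_V$ lies in one branch of $S_U$, say the one containing $S_{U_i}$. Their quartet is therefore $U_iV|U_{3-i}U'$. By (4), this contradicts (T2).

*Step 3: validity.* Let $a$ be the median of $r_{A_1},r_{A_2},r_{B_1}$, and let $b$ be the median of $r_{B_1},r_{B_2},r_{A_1}$. If neither candidate is a leaf, Step 2, (T3) and (4) show that the top quartet is $A_1A_2|B_1B_2$.

In all cases, the paths $[r_{A_1},r_{A_2}]$ and $[r_{B_1},r_{B_2}]$ are disjoint and are joined by $[a,b]$. Cutting the first and last edges of $[a,b]$ defines disjoint clades rooted at $a$ and $b$. By (T3), $d(a,b)\le 2g+4\xi\le 2g'$. The statistic in (T4) estimates $d(a,r_U)$ within $2\xi$, so that distance is at most $g'$. The same holds at $b$. Hence $A$ and $B$ fit these two clades. ∎

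### 3.3 The algorithm

Start a table with the $n$ leaves. For $t=2,\dots,n$ and each $s\in[n]^4$, consider the candidates $(A,B)$ of size $t$ and signature $s$ for which $A$ and $B$ are already in the table. Store the first one that passes, if there is one, in a fixed order on candidates. Finally, output the unrooted topology of any entry of size $n$.

The table has at most $n^5$ entries, so there are polynomially many tests. Suppose the estimates are accurate in all of them. By Lemma 6 and induction, all entries are valid. Every true subtree is stored, since it passes and has no valid competitor of the same size and signature. So there is an entry of size $n$, and every such entry has the correct unrooted topology.

## 4. Proof of Theorem 1(a)

We keep the lumping and the constants $\varepsilon,c_0$ of Section 2. The *type* of a tuple of sequences is their empirical joint distribution over the $k$ sites.

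### 4.1 Messages

Choose $N\ge q$ so that the probability simplex on $[q]$ can be partitioned into $N$ sets of $\ell^1$-diameter at most $c_0\varepsilon/4$. Put $m=N^2$, and identify $[N]^2$ with $[m]\supseteq[q]$.

For a law $P$ of $(Z,Z')$ on $[m]^2$ and a map $\phi:[m]\to[N]$, define
$$\operatorname{cost}(\phi,P)=\mathbb E_P\big\|P(Z'\in\cdot\mid Z)-P(Z'\in\cdot\mid\phi(Z))\big\|_1 .$$
This is continuous in $P$, since a symbol $z$ contributes at most $2P(Z=z)$.

Every candidate $A$ receives a **message** $Z_A\in[m]^k$. A leaf receives its observed sequence. For $A=(A_1,A_2)$, let $\phi_1$ minimize the cost for the type of $(Z_{A_1},Z_{A_2})$. Let $\phi_2$ minimize it for the type of $(Z_{A_2},Z_{A_1})$. Break ties by a fixed rule, and set, site by site,
$$Z_A=\big(\phi_1(Z_{A_1}),\phi_2(Z_{A_2})\big).$$
The message is an *equivariant* function of the data at the leaves of $A$: permuting the sites permutes $Z_A$ in the same way.

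For channels $C,C'$ with output alphabet $[m]$, put
$$P_{C,t,C'}=C^{\mathsf T}\operatorname{diag}(\pi)M_tC' .$$
This is the joint law of their outputs when they are placed at distance $t$.

**Lemma 7.** Let $C'$ be $\varepsilon$-good and $t\le2g+2$. If $\phi$ minimizes $\operatorname{cost}(\cdot,P_{C,t,C'})$ to within $c_0\varepsilon/4$, then $W(C,\phi C)\le\varepsilon/2$.

*Proof.* Let $p_Z$ and $p_{\phi(Z)}$ be the posteriors of the input of $C$ given $Z$ and given $\phi(Z)$. Put $e(\phi)=\mathbb E\|p_Z-p_{\phi(Z)}\|_1$, so that $W(C,\phi C)\le e(\phi)$.

The cost equals $\mathbb E\|(p_Z-p_{\phi(Z)})M_tC'\|_1$. By Lemma 5, it lies between $c_0e(\phi)$ and $e(\phi)$. Mapping $z$ to the cell containing $p_z$ gives $e\le c_0\varepsilon/4$. The given $\phi$ therefore has cost at most $c_0\varepsilon/2$, and so $e(\phi)\le\varepsilon/2$. ∎

### 4.2 Distances

We use the rectangular version of the log-det distance, as in [1]. Let $\operatorname{vol}(P)$ be the product of the $q$ largest singular values of $P$, and let $\kappa=-\operatorname{tr}Q$. Define the continuous function
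$$\mathsf d(P)=\min\Big\{R,\ -\frac1\kappa\log\frac{\operatorname{vol}(P)}{\prod_x\pi_x}\Big\}.$$
For $U\ne V$, let $\hat d(U,V)$ be its value at the type of $(Z_U,Z_V)$.

For $\varepsilon$-good $C,C'$, polar decomposition and $\det M_t=e^{-\kappa t}$ give
$$\mathsf d(P_{C,t,C'})=\min\{R,\ t+b(C)+b(C')\},\qquad b(C)=-\frac{\log\det(CC^{\mathsf T})}{2\kappa}.\tag{5}$$
By Lemma 5, the singular values of $C$ are at least $c_0/\sqrt m$. Together with Hadamard's inequality, this gives
$$0\le b(C)\le\beta:=\frac q{2\kappa}\log\frac m{c_0^2}.$$
The identity channel has $b=0$.

Run the algorithm of Section 3 with this $\beta$ and with $\xi=\min(f,\varepsilon)/10$. Since $m$ is constant, it takes polynomial time.

By uniform continuity, fix $\delta>0$ such that:

* **(D1)** Changing $P$ by at most $\delta$ in $\ell^1$ changes every cost by at most $c_0\varepsilon/8$, and changes $\mathsf d$ by at most $\xi$.
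* **(D2)** If a law on $[q]\times[m]$ is within $\delta$ of $\pi_xC(x,z)$, then its first marginal is positive and its conditional channel is within $W$-distance $\varepsilon/2$ of $C$.

### 4.3 Reusing the sites

In the rest of this section, $\sigma_v$ denotes the whole sequence at $v$. For a clade $S$ and $Z\in[m]^k$, the **empirical channel** of $Z$ at $S$ is the conditional law of the second coordinate in the type of $(\sigma_{r(S)},Z)$. If a state $x$ does not occur, let row $x$ be the point mass at $x$.

**Lemma 8.** Let $S,S'$ be disjoint clades with roots $a,b$, and let $v$ be a vertex of $[a,b]$. Let $Z,Z'\in[m]^k$ be equivariant functions of the leaf data in $S,S'$ respectively, with empirical channels $C,C'$. With probability at least $1-Ke^{-ck}$, the type of $(\sigma_v,Z,Z')$ is within $\delta$ in $\ell^1$ of
$$\pi_x\,(M_{d(v,a)}C)(x,z)\,(M_{d(v,b)}C')(x,z').\tag{6}$$
The constants depend only on $q,m,\delta$.

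*Proof.* By Hoeffding's inequality, the type of $(\sigma_v,\sigma_a,\sigma_b)$ is within $\delta/2$ of its expectation, except with probability $Ke^{-ck}$. Condition on three sequences for which this holds.

The variables $Z,Z'$ are now independent. The law of $Z$ is invariant under site permutations that fix $\sigma_a$. These permutations act transitively on the sequences with a given empirical channel. The same holds for $Z'$ and $\sigma_b$. Thus, after conditioning also on $C,C'$, the two messages are independent and uniform among the sequences with those empirical channels.

Generate $\tilde Z,\tilde Z'$ by passing the entries of $\sigma_a,\sigma_b$ independently through $C,C'$. The expected type of $(\sigma_v,\tilde Z,\tilde Z')$ is within $\delta/2$ of (6). By Hoeffding's inequality, its actual type is within $\delta$ of (6), except with probability $Ke^{-ck}$.

The empirical channels of $\tilde Z,\tilde Z'$ equal $C,C'$ with probability at least $(k+1)^{-2qm}$. This is the standard lower bound on the probability of a type class under its own distribution [2, Section 11.1], applied to each row. Conditioned on that event, $(\tilde Z,\tilde Z')$ has the law of $(Z,Z')$. The failure probability is therefore at most $(k+1)^{2qm}Ke^{-ck}$, and the polynomial factor can be absorbed into the constants. ∎

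For the analysis, define an **ideal run** of the algorithm, in which a pair is eligible for storage only if it passes *and is valid*. Let $\mathcal F(S)$ be the set of entries of the ideal table that fit $S$.

**Lemma 9.** For fixed $T$, the set $\mathcal F(S)$ is a function of the leaf data in $S$ alone, and it is invariant under permutations of the sites.

*Proof.* Induct on $|S|$. The claim is clear for singletons.

Whether a valid pair $(A,B)$ fits $S$ depends only on $S_A,S_B$, and hence only on its signature. Fix a signature $s$ for which it does. The corresponding clades $S_A,S_B$ are proper subclades of $S$. The ideal entry at $(t,s)$ is the first passing pair of size $t$ and signature $s$ in $\mathcal F(S_A)\times\mathcal F(S_B)$. Its test uses only types of messages computed from leaves of that pair. The induction hypothesis completes the proof. ∎

List $\mathcal F(S)$ in the fixed order. For $j\le n^5$, let $Z^{S,j}$ be the message of its $j$th element, or a constant sequence if there is no such element. By Lemma 9, $Z^{S,j}$ is an equivariant function of the data in $S$.

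Apply Lemma 8 to all $Z^{S,j},Z^{S',j'}$ with $S,S'$ disjoint, and all $v$ between their roots. There are $O(n^{13})$ choices. For $k=\lceil K\log n\rceil$ with $K$ large, all the conclusions hold with probability $1-O(n^{-\gamma})$. Call this event $\mathcal E$.

### 4.4 Completing the proof

**Lemma 10.** On $\mathcal E$, for every clade $S$ and every $A\in\mathcal F(S)$, the empirical channel of $Z_A$ at $S$ is $(\varepsilon/2)$-good.

*Proof.* Induct on the size of $A$. A leaf has the identity channel.

Otherwise, let $A_i\in\mathcal F(S_i)$ witness that $A$ fits $S$, and put $t_i=d(r(S),r(S_i))\in[f,g+\varepsilon]$. The empirical channels $C_i$ of $Z_{A_i}$ at $S_i$ are $(\varepsilon/2)$-good by induction.

On $\mathcal E$, the type of $(Z_{A_1},Z_{A_2})$ is within $\delta$ of $P_{C_1,t_1+t_2,C_2}$. By (D1) and Lemma 7, $W(C_i,\phi_iC_i)\le\varepsilon/2$ for $i=1,2$. So each $\phi_iC_i$ is $\varepsilon$-good. By Lemma 5, the channel
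$$C^*=M_{t_1}(\phi_1C_1)\otimes M_{t_2}(\phi_2C_2)$$
is good.

Now use (6) with $v=r(S)$, and apply $\phi_1,\phi_2$ to its last two coordinates. The type of $(\sigma_{r(S)},Z_A)$ is within $\delta$ of $\pi_xC^*(x,z)$. The claim follows from (D2). ∎

On $\mathcal E$, Lemma 10, (5) and (D1) show that the estimates are accurate for every pair of ideal entries with disjoint leaf sets. By Lemma 6, every such pair that passes is valid. Induction on size shows that the actual and ideal runs coincide. By Section 3.3, the output is correct. This proves Theorem 1(a). ∎

## 5. Proof of Theorem 1(b)

We use the same dynamic program, with linear estimators as in [12, 15]. No lumping is applied. Put
$$h=\lceil\log_2n\rceil+1,\qquad \xi=\frac{\min(f,1)}{10h},\qquad \beta=2g+3+\frac{\log2}{\lambda}.$$
With each entry, store its (T4) statistics. An entry then carries a length estimate for each of its edges except the two at its root. If the tests so far used accurate estimates, Lemma 6 shows that each stored length has error at most $2\xi$.

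**Estimators.** For a node $y$ of an entry $V$, let $|y|$ be its depth in $V$. For a leaf $x$, let $\hat D(x)$ be the sum of the stored lengths on the path from the root to $x$, omitting the first edge. At each site define
$$L_V=\sum_{x:\,|x|\le h}w_x\,\nu(\sigma_x),\qquad w_x=2^{-|x|}e^{\lambda\hat D(x)} .$$
The weights $2^{-|x|}$ sum to one over all leaves of $V$. Those with $|x|\le h$ therefore sum to at least $1/2$.

Give an entry $U$ the message $Z_U=L_V$, where $V$ is its *smaller* child, with ties broken by a fixed rule. For a leaf, take $V=U$.

If $U$ fits $S$, then $|\hat D(x)-d(r(S),x)|\le2g'+2\xi h\le 2g+3$ for each leaf in the sum. Hence
$$\mathbb E[Z_U\mid\sigma_{r(S)}]=e^{-\lambda b_U}\nu(\sigma_{r(S)}),\qquad |b_U|\le\beta,$$
with $b_U=0$ for leaves. The expectation is over a fresh site, with the coefficients held fixed. For disjoint clades, it follows that
$$\mathbb E[Z_UZ_{U'}]=e^{-\lambda(d(r_U,r_{U'})+b_U+b_{U'})}.\tag{7}$$

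**Concentration.** Suppose $V$ fits a clade, and identify its nodes with the corresponding vertices of $T$. Put
$$a_y=\sum_{x\text{ below }y,\ |x|\le h}w_xe^{-\lambda d(y,x)} .$$
Let $\zeta_y=\nu(\sigma_y)$ at the root. At any other node $y$, with parent $y^-$, let
$$\zeta_y=\nu(\sigma_y)-e^{-\lambda d(y,y^-)}\nu(\sigma_{y^-}).$$
Then $L_V=\sum_ya_y\zeta_y$. In top-down order, the $\zeta_y$ are bounded martingale differences.

For $x$ below $y$ with $|x|\le h$, we have $\hat D(x)\le g'|y|+d(y,x)+1$. Since $4\xi h\le1$, this gives $a_y\le K2^{-|y|}e^{\lambda g|y|}$. Also, $a_y=0$ when $|y|>h$. As $e^{2\lambda g}/2=2^{\alpha/2}>1$,
$$\sum_ya_y^2\le K\sum_{j\le h}2^{j\alpha/2}\le Kn^{\alpha/2}.$$
By Azuma's inequality, $L_V$ is subgaussian with variance proxy $Kn^{\alpha/2}$. A product $L_VL_{V'}$ therefore has subexponential norm at most $Kn^{\alpha/2}$. For $\delta\le1$, Bernstein's inequality shows that its average over $k_0$ fresh sites has error at most $\delta$, except with probability
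$$2\exp(-ck_0\delta^2/n^\alpha).\tag{8}$$

**Batches.** Use $\lceil\log_2n\rceil$ independent batches of $k_0=\lceil Kn^\alpha\log^3n\rceil$ sites. Batch $j\ge0$ is used to test candidates with sizes in $(2^j,2^{j+1}]$. Every message in these tests is $L_V$ for an entry $V$ of size at most $2^j$. So its coefficients are determined by earlier batches.

For $U\neq U'$, set $\hat d(U,U')=\min\{R,-\lambda^{-1}\log u\}$, where $u$ is the batch average of $Z_UZ_{U'}$. Use the value $R$ if $u\le0$. This is a Lipschitz function of $u$, with a constant independent of $n$.

Condition on the earlier batches, and suppose their estimates were accurate. Apply (8) with $\delta=c\xi$ to the at most $n^{10}$ pairs of earlier entries that fit clades. By (7) and induction on size, the estimates in all tests of the batch are accurate, except with probability $n^{-\gamma-1}$.

A union bound over the batches and Section 3.3 complete the proof. The total number of sites is $O(n^\alpha\log^4n)$. ∎

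## 6. Proof of Theorem 1(c)

In this section, norms and inner products are those of $L^2(\pi)$. For a channel $C$, put
$$\chi(C)=\int\|\ell-\mathbf 1\|^2d\mu_C .$$
This quantity does not increase when the output is processed. By Pinsker's inequality, it is at most $K\,I(\pi,C)$. Since the model is not solvable, there is a phylogeny $H_0$ whose channel has arbitrarily small $\chi$.

Build $H_{j+1}$ by joining two copies of $H_j$ with edges of length $g$. Write $\chi_j$ for the value of $\chi$ on $H_j$, and put $\theta=e^{-\lambda g}$. In the spirit of Janson and Mossel [7], we claim that
$$\chi_{j+1}\le2\theta^2\chi_j+K\chi_j^2,\tag{9}$$
where $K$ does not depend on $H_0$.

To see this, let $u,u'$ be independent copies of $M_g\ell-\mathbf 1$, where $\ell$ is the likelihood vector of $H_j$. They are bounded, have mean zero, and satisfy $\mathbb E\|u\|^2\le\theta^2\chi_j$. Formula (2), with $\eta=0$, gives
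$$1+\chi_{j+1}=\mathbb E\,\frac{\|(\mathbf 1+u)(\mathbf 1+u')\|^2}{1+\langle u,u'\rangle}.$$
The denominator is bounded below. Its reciprocal is therefore $1-\langle u,u'\rangle+O(\|u\|^2\|u'\|^2)$.

Expand the resulting polynomial. The terms involving at most one of $u,u'$ have total expectation $1+2\mathbb E\|u\|^2$. Mixed terms that are linear in either variable have expectation zero. All other terms are $O(\|u\|^2\|u'\|^2)$. This proves (9).

We have $2\theta^2=2^{-\alpha/2}<1$. Fix $H_0$ with $2\theta^2+K\chi_0<1$. Then $\chi_j$ decays geometrically, so $\prod_j(1+K\chi_j/(2\theta^2))$ converges. Applying (9) again gives
$$\chi_j=O(2^{-j\alpha/2}).$$

Given a large $n$, choose $j$ maximal such that four copies of $H_j$ have at most $n$ leaves in total. Replace one leaf by a subtree to bring the total to exactly $n$. This only processes the output of that copy. So each of the four trees has $\chi=O(n^{-\alpha/2})$.

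Give the four trees disjoint label sets, and join their roots in each of the three quartet topologies, using edges of length $g$. Let $P$ be the single-site law for one of these topologies. Let $P_0$ be the product of the leaf laws of the four trees, which is the same for all three topologies. If $X_1,\dots,X_4$ are the states at the four roots, then
$$\frac{dP}{dP_0}=\mathbb E_X\prod_{i=1}^4\ell_i(X_i).$$
Expand this in the variables $\ell_i-\mathbf 1$. The linear terms vanish, since each $X_i$ has law $\pi$. Hence
$$\Big|\frac{dP}{dP_0}-1\Big|\le K\sum_{i<i'}\|\ell_i-\mathbf 1\|\,\|\ell_{i'}-\mathbf 1\| .$$
The $\ell_i$ are independent under $P_0$, so $\chi^2(P\,\|\,P_0)\le Kn^{-\alpha}$. Therefore
$$\mathrm{TV}(P^{\otimes k},P_0^{\otimes k})\le\tfrac12\sqrt{e^{Kkn^{-\alpha}}-1}.$$
For $k\le cn^\alpha$, this is at most $1/4$. The average success probability of any estimator over the three topologies is then at most $1/3+1/4<2/3$. ∎

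## 7. Proof of Corollary 2

**Part 1.** We recall why $g<g_{\rm KS}$ implies solvability. On any phylogeny, the estimator
$$L=\sum_x2^{-|x|}e^{\lambda d(\rho,x)}\nu(\sigma_x)$$
satisfies $\mathbb E[L\,\nu(\sigma_\rho)]=1$ and $\mathbb EL^2\le\sum_{j\ge0}(e^{2\lambda g}/2)^j$, by [15, Proposition 1]. The Cauchy–Schwarz and Pinsker inequalities give a uniform lower bound on the mutual information.

Adding $\eta J$ changes $\lambda$ to $\lambda+\eta$. So the same argument applies to $Q+\eta J$ for small $\eta$, and Theorem 1(a) applies.

**Part 2.** If $g>g_c$, the model is not solvable. Also $g>g_{\rm KS}$, since $g_c\ge g_{\rm KS}$ by Part 1. Apply Theorem 1(b) and (c).

If $g<g_c$, choose $t>g$ such that reconstruction is possible on complete trees with lengths $t$. For small $\eta>0$ and all $s\le g$, the matrix $tQ-s(Q+\eta J)$ is a rate matrix of the same class as $Q$. Since $Q$ and $J$ commute, $M_t=M_s^\eta E_s$, where $E_s$ is a transition matrix of that class.

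The effect of inserting $E_s$ on an edge can be simulated from the leaf data. In the equal-input case, replace all leaves below the edge by an independent stationary sample, with the appropriate probability. In the group-based case, add one random group element to all of them. We can also simulate further evolution below the leaves.

Thus, from any phylogeny under $Q+\eta J$, we can simulate a complete tree with lengths $t$ under $Q$ and with the same root state. By data processing, $(Q+\eta J,f,g)$ is solvable. Apply Theorem 1(a).

**Part 3.** The values of $s$ for which $Q+sJ$ has positive off-diagonal entries form an open interval. By (1) and induction on the tree, increasing $s$ makes every root channel smaller in the less-noisy order. So there is $s_c\in[-\infty,\infty]$ such that the model is solvable for $s<s_c$ and not solvable for $s>s_c$.

For $s<s_c$, Theorem 1(a) applies. For $s>s_c$, choose an admissible $s'\in(s_c,s)$. By Part 1,
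$$g\ge g_{\rm KS}(Q+s'J)>g_{\rm KS}(Q+sJ),$$
so Theorem 1(b) and (c) apply. The statement about almost every $Q$ follows from Fubini's theorem. ∎

## 8. Proof of Theorem 3

The argument uses Schur independence, as in the work of Kueng and Tropp on binary matrix factorization [9].

For each state $x$, let $X^{(x)}\in\{0,1\}^{n\times k}$ indicate its occurrences in the data. The pairwise empirical distributions give all the matrices $X^{(x)}(X^{(y)})^{\mathsf T}$. Write $X=X^{(1)}$, with columns $X_1,\dots,X_k$. Let $\mathcal G$ be the event that the entrywise products $X_i\circ X_j$, for $i\le j$, are linearly independent.

**Probability of $\mathcal G$.** Condition on all internal sequences. The entries of $X$ are then independent Bernoulli variables with parameters in $[p,1-p]$, where $p>0$ is the least entry of $M_t$ over $t\in[f,g]$.

A nonzero multilinear polynomial of degree at most two is nonzero on a given row with probability at least $p^2$. To see this, fix all variables outside a monomial of maximal degree. What remains is a nonzero polynomial in at most two variables.

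Expose the rows of the matrix with columns $X_i\circ X_j$ one at a time. Until its rank is full, some such polynomial vanishes on all earlier rows. So each new row increases the rank with conditional probability at least $p^2$. If $k(k+1)/2\le p^2n/2$, Chernoff's bound gives $\mathbb P(\mathcal G^c)\le e^{-p^2n/8}$.

**Recovery on $\mathcal G$.** The matrix $X$ has rank $k$. Its column space is known, since it is the range of $XX^{\mathsf T}$. A vector $z=\sum_ic_iX_i$ is binary exactly when
$$0=z\circ z-z=\sum_i(c_i^2-c_i)X_i+2\sum_{i<j}c_ic_j\,X_i\circ X_j .$$
On $\mathcal G$, this forces $z=0$ or $z=X_i$ for some $i$. So the columns of $X$ are precisely the nonzero binary vectors in a known $k$-dimensional space.

Choose $k$ coordinates that determine a vector in this space, and try all $2^k$ binary assignments to them. This finds $X$ up to column order. Each known matrix $X(X^{(y)})^{\mathsf T}$ then determines $X^{(y)}$ in the same column order.

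The running time is $2^k\operatorname{poly}(n)$, which is polynomial for $k=O(\log n)$. The algorithm of Section 4 does not depend on the order of the sites, so it can be run on the recovered data. ∎
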